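\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\C{\mathcal C}
\def\e{\mathbf e}
\def\w{\omega}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\p{\mathsf p}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[Fractional kinetics for the directed edge reinforced walk]{A fractional kinetics limit for the directed edge reinforced random walk in dimension $d\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the directed edge reinforced random walk on $\Z^d$, $d\ge3$, or equivalently the random walk in Dirichlet environment (RWDE), at strong reinforcement: the trap exponent $\kappa$ is at most $1$. From a non-symmetric random Schr\"odinger operator with wired boundary condition, we construct a stationary invariant measure with moment bounds from above and below. We use it to identify the quenched scaling limit of the walk. For symmetric weights and $\kappa<1$, the scale is $n^{\kappa/2}$ and the limit is a Brownian motion time-changed by the inverse of an independent $\kappa$-stable subordinator. For $\kappa=1$, the scale is $\sqrt{n/\log n}$ and the limit is a Brownian motion. For non-symmetric weights, the same limits describe the fluctuations orthogonal to the drift.
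\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the directed edge reinforced random walk on $\Z^d$ at strong reinforcement. We begin with its definition. Let $(\e_1,\dots,\e_d)$ be the canonical basis, set $\e_{i+d}=-\e_i$, and fix positive weights $\alpha_1,\dots,\alpha_{2d}$. The walk $(X_n)$ starts at $0$. When it is at $x$, it jumps to $x+\e_i$ with probability proportional to
\[
\alpha_i+\#\{\text{earlier jumps from $x$ to $x+\e_i$}\}.
\]
Each site carries a P\'olya urn. The walk therefore has the annealed law of the random walk in Dirichlet environment (RWDE), a non-reversible Markov chain whose transition probabilities are i.i.d.\ Dirichlet vectors; see the survey \cite{ST}. Its behaviour is governed by
\[
d_\alpha=\sum_{i=1}^{2d}\alpha_i\e_i,\qquad
\kappa=2\sum_{i=1}^{2d}\alpha_i-\max_{1\le i\le d}(\alpha_i+\alpha_{i+d}).
\]

Tournier \cite{Tou} showed that $\kappa$ is the integrability exponent of the time spent in finite sets, the strongest traps being pairs of neighbours. For $d\ge3$, Sabot proved that the walk is transient \cite{S1}, and that the environment seen from the particle has an absolutely continuous invariant probability if and only if $\kappa>1$ \cite{S2}. We are interested in the other regime, $\kappa\le1$. There, Bouchet \cite{Bou} constructed an invariant probability for an accelerated walk, and showed that the displacement is $n^{\kappa+o(1)}$ when $d_\alpha\ne0$. Poudevigne \cite{Pou} then found the annealed limit law, again for $d_\alpha\neq0$. These two asymptotic results rely on directional transience, which fails when $d_\alpha=0$. In that case, which includes equal weights, the scaling limit has to our knowledge remained open.

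We determine this limit. To describe the answer, take $d\ge3$ and all weights equal to $a$, so that $\kappa=(4d-2)a$. If $a<1/(4d-2)$, then in almost every environment
\[
\big(n^{-(2d-1)a}X_{\lfloor nt\rfloor}\big)_{t\ge0}\ \Longrightarrow\ \big(\mathsf B(L_t)\big)_{t\ge0},
\]
where $\mathsf B$ is a non-degenerate Brownian motion and $L$ is the inverse of an independent $\kappa$-stable subordinator. If $a=1/(4d-2)$, the limit is Brownian on the scale $\sqrt{n/\log n}$. The process $\mathsf B(L)$ is called fractional kinetics. It was obtained for reversible trap and conductance models by Ben Arous and \v Cern\'y \cite{BAC}, Barlow and \v Cern\'y \cite{BC}, and Mourrat \cite{Mou}.

Our starting point is an idea of Sabot and Zeng \cite{SZ}. For the vertex reinforced jump process, they solve $H\psi=0$ in a finite set, with $\psi=1$ outside, where $H$ is a random Schr\"odinger operator. The limit $\psi$ is stationary, and moments of $\psi$ and $1/\psi$ lead to an invariance principle. We carry out this construction for the non-symmetric operator attached to the Dirichlet environment. In place of their martingale property we use time reversal, through the flow identity of \cite{S2}. With the wired normalization, this identity bounds $\psi$ and $1/\psi$ at once.

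The resulting conductances are divergence-free but not symmetric. Invariance principles for such conductances require an $\mathcal H_{-1}$ condition, see \cite{Toth}, and we do not assume one. Instead we combine the bounds on $\psi^{\pm1}$ with the independence of the environment to prove a variance estimate, in the spirit of Gloria and Otto \cite{GO}. Applied to the position of the walk, this estimate produces the Brownian motion. Applied to the Laplace transform of the elapsed time, it reduces the study of the clock to one annealed computation, which produces the subordinator.

\section{Statements of the results}
\subsection{Notations}
Throughout, $d\ge3$ and $\kappa\le1$. We write $|x|$ for the supremum norm, $B(x,r)$ for the cube $\{y\in\Z^d:|y-x|\le r\}$, and $x\sim y$ for nearest neighbours. A directed edge $f$ has tail $\underline f$ and head $\overline f$, and the edge $(x,x+\e_i)$ has weight $\alpha_i$.

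Under $\P$, the vectors $\w_x=(\w_{x,y})_{y\sim x}$ are independent, with Dirichlet law of parameters $(\alpha_{x,y})_{y\sim x}$. We denote by $P_x$ and $E_x$ the law and expectation of the Markov chain $(X_n)$ with transition probabilities $\w$ started at $x$. We denote by $g(x)$ its mean number of visits to $x$ under $P_x$. The shifts of the environment are $\tau_x$, and a function $F(x)$ of $x$ and $\w$ is \emph{stationary} if $F(x)=F(0)\circ\tau_x$.

\subsection{A stationary invariant measure}
Given an integer $m\ge0$ and $\eps\in(0,\frac12)$, call a site $x$ \emph{good} if $\w_{y,z}\ge\eps$ for all $y\in B(x,m)$ and $z\sim y$. Otherwise call it \emph{bad}.

\begin{proposition}\label{p:pi}
There is a stationary function $\pi(x)\in(0,\infty)$ such that, a.s.,
\[
\pi(y)=\sum_{x\sim y}\pi(x)\w_{x,y}\qquad\text{for all }y\in\Z^d,
\]
and with the following property. For every $p\ge1$ there is $m$ such that, for every $\eps$,
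\[
\E\big[(\pi(0)^p+\pi(0)^{-p})\one_{\{0\text{ is good}\}}\big]<\infty .
\]
\end{proposition}
\begin{remark}
The positive moments are a variant of those obtained on tori in \cite{S2,Bou}. We need the negative moments as well.
\end{remark}

\subsection{Scaling limits}
Let $V$ be the subordinator with $E[e^{-\zeta V_t}]=e^{-t\zeta^\kappa}$, and let $L_t=\inf\{s:V_s>t\}$. For $\kappa=1$ this means $L_t=t$. Set
\[
b_n=n^{\kappa/2}\quad\text{if }\kappa<1,\qquad b_n=\sqrt{n/\log n}\quad\text{if }\kappa=1 .
\]
The symbol $\Rightarrow$ denotes convergence in law for the Skorokhod topology. Here is the main result.

\begin{theorem}\label{t:sym}
Assume $d\ge3$, $\kappa\le1$ and $d_\alpha=0$. There is a deterministic positive definite matrix $\Sigma$ such that, for $\P$-almost every $\w$, under $P_0$,
\[
\big(b_n^{-1}X_{\lfloor nt\rfloor}\big)_{t\ge0}\Longrightarrow\big(\mathsf B(L_t)\big)_{t\ge0},
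\]
where $\mathsf B$ is a Brownian motion with covariance $\Sigma$, independent of $L$.
\end{theorem}

This is a special case of the next statement, which holds with or without drift.

\begin{theorem}\label{t:gen}
Assume $d\ge3$ and $\kappa\le1$. There are a deterministic vector $\bar v$, equal to $0$ if $d_\alpha=0$, and a deterministic positive definite matrix $\Sigma$ such that, for $\P$-almost every $\w$, under $P_0$,
\[
\big(b_n^{-2}X_{\lfloor nt\rfloor},\ b_n^{-1}\Pi X_{\lfloor nt\rfloor}\big)_{t\ge0}\Longrightarrow\big(L_t\bar v,\ \Pi\mathsf B(L_t)\big)_{t\ge0}.
\]
Here $\Pi$ is the orthogonal projection on $\bar v^\perp$, and $\mathsf B$ is as in Theorem~\ref{t:sym}.
\end{theorem}

Integrating over $\w$, both theorems hold for the directed edge reinforced random walk.

\begin{remark}
For $d_\alpha\ne0$, the annealed convergence of the first component is the result of \cite{Pou}, which identifies $\bar v$ as a positive multiple of $d_\alpha$. Theorem~\ref{t:gen} makes that result quenched and adds the transverse fluctuations. For biased random conductances, annealed transverse fluctuations of this type were obtained in \cite{FK}.
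\end{remark}

\subsection{Open questions}
The case $d=2$ is not covered, since we use both the finite energy of flows to infinity and the Sobolev inequality. We have no formula for $\Sigma$. It would also be natural to look for a quenched local limit theorem, in which $\pi$ should appear.

\subsection{Organization of the paper}
Section~\ref{s:dir} recalls two results of \cite{S1} and derives a priori estimates on traps. Proposition~\ref{p:pi} is proved in Section~\ref{s:wired}. Section~\ref{s:good} introduces the walk observed on good sites, and Section~\ref{s:var} contains the variance estimate. We apply it to the position in Section~\ref{s:mart} and to the clock in Section~\ref{s:clock}. The theorems are proved in Section~\ref{s:limit}.

\section{Dirichlet environments on general graphs}\label{s:dir}
\subsection{Time reversal and moments of the Green function}
For a function $\theta$ on the edges of a directed graph, let $\dive\theta(x)=\sum_{\underline f=x}\theta_f-\sum_{\overline f=x}\theta_f$. For a set $A$ of vertices, let $\partial A$ be the set of edges leaving $A$, and let $\alpha(\partial A)$ be their total weight.

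\begin{theoA}[Lemma 1 of \cite{S1}]\label{A}
Consider a finite strongly connected directed graph, possibly with multiple edges, with positive weights such that $\dive\alpha=0$. Let $\w$ be a Dirichlet environment with these weights, and let $\varpi$ be its invariant measure. Then $\check\w_f=\varpi(\underline f)\w_f/\varpi(\overline f)$ is a Dirichlet environment on the reversed graph, each reversed edge keeping its weight.
\end{theoA}

\begin{theoA}[Theorem 2 of \cite{S1}]\label{B}
Consider a connected simple graph of bounded degree on which the simple random walk is transient, and give each edge both orientations. Let the weights be bounded away from $0$ and $\infty$, with $\dive\alpha\ge0$. Assume that, for some increasing sequence of radii, the shells between consecutive balls centred at $x_0$ are connected. Then the Green function of the RWDE at $(x_0,x_0)$ has a finite moment of order $s>0$ whenever
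\[
s<\min\{\alpha(\partial A):\ A\text{ finite and connected},\ A\supsetneq\{x_0\}\}.
\]
In particular, on $\Z^d$, $\E[g(0)^s]<\infty$ for $0<s<\kappa$.
\end{theoA}

\subsection{A priori estimates on traps}
A \emph{pair} is a set $I=\{x,y\}$ with $x\sim y$. Let $\kappa_I=\alpha(\partial I)$, so that $\kappa=\min_I\kappa_I$. For $f\in\partial I$, write $\w_f=t\xi_f$ with $t=\sum_{f\in\partial I}\w_f$. On its range, the law of $(t,\xi)$ is a constant multiple of
\begin{equation}\label{e:polar}
t^{\kappa_I-1}\,\w_{x,y}^{\alpha_{x,y}-1}\,\w_{y,x}^{\alpha_{y,x}-1}\,dt\,\mathcal D_I(d\xi),
\end{equation}
where $\mathcal D_I$ is the Dirichlet law with parameters $(\alpha_f)_{f\in\partial I}$. We call $I$ a \emph{trap} if $t<\eps$. Since $\eps<\frac12$, distinct traps are disjoint.

For $f\in\partial I$, let $a_f=P_{\overline f}(X\text{ never visits }I)$. This depends only on the environment outside $I$. Set $\xi\cdot a=\sum_f\xi_fa_f$ and
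\[
\Gamma_I=\int(\xi\cdot a)^{-\kappa}\,\mathcal D_I(d\xi)\ \ge 1 .
\]
The next lemma says that larger sets trap less than pairs do, a fact also used in \cite{Pou}.

\begin{lemma}\label{l:mom}
There is $\kappa'>\kappa$, depending only on the weights, such that for $0<s<\kappa'$ and every pair $I$,
\[
\E\int(\xi\cdot a)^{-s}\,\mathcal D_I(d\xi)<\infty,\qquad \E\big[g(0)^s\one_{\{0\text{ is in no trap}\}}\big]<\infty.
\]
In particular, $\Gamma_I\in L^t(\P)$ for $1\le t<\kappa'/\kappa$.
\end{lemma}
\begin{proof}
Contract $I$ to one vertex, and give this vertex the transition probabilities $\xi\sim\mathcal D_I$. We get a Dirichlet environment to which Theorem~\ref{B} applies. Its Green function at the new vertex is $(\xi\cdot a)^{-1}$.

Let $A\subset\Z^d$ be finite and connected, with at least three sites, and let $n_i$ be the number of lines of direction $\e_i$ that meet $A$. Then $\alpha(\partial A)\ge\sum_{i\le d}n_i(\alpha_i+\alpha_{i+d})$. Looking at a connected subset of three sites, we see that $n_i\ge2$ for all $i$ but at most one, and that $n_i\ge3$ for some $i$, as $d\ge3$. So $\alpha(\partial A)\ge\kappa':=\kappa+\min_{i\le d}(\alpha_i+\alpha_{i+d})$. This gives the first bound, and Jensen's inequality gives the claim on $\Gamma_I$.

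For the second bound, let $y\sim0$ and $I=\{0,y\}$. On the event $\w_{0,y}\ge1/(2d)$, which occurs for at least one $y$,
\[
\frac1{g(0)}\ge\sum_{f\in\partial I,\,\underline f=0}\w_fa_f+\w_{0,y}\sum_{f\in\partial I,\,\underline f=y}\w_fa_f\ge\frac{t\,\xi\cdot a}{2d}.
\]
It is thus enough to integrate $(t\,\xi\cdot a)^{-s}\one_{t\ge\eps}$ against \eqref{e:polar}. This function changes by a factor at most $2^s$ when $\w_{0,y}$ ranges over $(0,\frac12]$, the ratios of the other transition probabilities at $0$ being fixed. The same holds for $\w_{y,0}$. Hence the two integrable factors involving $\w_{0,y}$ and $\w_{y,0}$ can be removed from \eqref{e:polar} at the cost of a constant. Since $\eps\le t\le2$, the first bound concludes the proof.
\end{proof}

\section{The wired boundary condition: proof of Proposition~\ref{p:pi}}\label{s:wired}
Let $(W_f)$ be independent Gamma variables with parameters $(\alpha_f,1)$, and set $\beta_x=\sum_yW_{x,y}$. Then $\w_{x,y}=W_{x,y}/\beta_x$ has law $\P$ and is independent of $\beta$. Consider the operator $H=\beta-W$. For a cube $U$, define $\psi_U$ by
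\[
\psi_UH=0\ \text{ on }U,\qquad\psi_U=1\ \text{ outside }U.
\]
To interpret this, contract $U^c$ to a vertex $\delta$, keeping the set $E_U$ of edges that have an end in $U$. Then $\psi_U$ is the invariant measure of the jump process with rates $W$ on this graph, normalized by $\psi_U(\delta)=1$. In particular it exists and is positive.

The contracted graph satisfies $\dive\alpha=0$. Define $\beta_\delta$ and $\w_\delta$ as at the other vertices. The discrete chain has invariant measure $\beta\psi_U$, so
\[
\check W_f:=\frac{\psi_U(\underline f)}{\psi_U(\overline f)}W_f=\beta_{\overline f}\,\check\w_f .
\]
Since $\check\w$ is a function of $\w$, it is independent of $\beta$. By Theorem~\ref{A}, $(\check W_f)_{f\in E_U}$ has the law of $(W_f)_{f\in E_U}$.

Let $\rho$ be the uniform probability on a cube of radius $m$. The unit current flow $\theta$ from $\rho$ to infinity in $\Z^d$ satisfies $\dive\theta=\rho$ and $\|\theta\|_2^2\le C(m+1)^{2-d}$. Summation by parts gives
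\[
\langle\rho,\log\psi_U\rangle=\sum_{f\in E_U}\theta_f(\log\check W_f-\log W_f).
\]
If $4|s|\,\|\theta\|_2\le\min_i\alpha_i$, then the Cauchy--Schwarz inequality and a Taylor expansion of the logarithm of the Gamma function yield, uniformly in $U$,
\begin{equation}\label{e:geo}
\E\, e^{s\langle\rho,\log\psi_U\rangle}\le\prod_{f\in E_U}\frac{\sqrt{\Gamma(\alpha_f+2s\theta_f)\Gamma(\alpha_f-2s\theta_f)}}{\Gamma(\alpha_f)}\le e^{Cs^2\|\theta\|_2^2}.
\end{equation}

Take $U_n=B(z_n,2n)$, with $z_n$ uniform in $B(0,n)$ and independent of $W$. By \eqref{e:geo} with $m=0$, the laws of $(W,\log\psi_{U_n})$ are tight for the product topology. A limit point $(W,\log\psi)$ has a translation invariant law and satisfies $\psi H=0$ on $\Z^d$. By Fatou's lemma it also satisfies \eqref{e:geo}.

The measure $\tilde\pi=\beta\psi$ is invariant for $\w$, so $\tilde\pi(y)\ge\tilde\pi(x)\w_{x,y}$. Let $\rho$ be uniform on $B(0,m)$. If $0$ is good, then $\eps^{dm}\le\tilde\pi(y)/\tilde\pi(0)\le\eps^{-dm}$ on $B(0,m)$, and therefore
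\[
\tilde\pi(0)^{\pm p}\one_{\{0\text{ is good}\}}\le\eps^{-dmp}\,e^{\pm p\langle\rho,\log\psi\rangle}\,e^{\pm p\langle\rho,\log\beta\rangle}.
\]
For $m$ large, both exponentials are square integrable. Set $\pi(x)=\E[\tilde\pi(x)\mid\w]$. This function is stationary and invariant, and it satisfies the moment bound by Jensen's inequality. Letting $\eps\to0$ shows that $0<\pi(0)<\infty$ a.s.\qed

\section{The walk on the cluster of good sites}\label{s:good}
We now observe the walk on a percolation cluster, as is done for degenerate conductances in \cite{BP,Mat}.

The parameters are chosen in the following order. First $p$ is taken large, depending only on $d$ and the weights; finitely many conditions on $p$ appear below. Then $m$ is given by Proposition~\ref{p:pi}, and finally $\eps$ is taken small. Constants $C,c>0$ may depend on all of these. The letter $K$ stands for exponents that depend on $d$ only. All may change from line to line.

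\subsection{Geometry}
Two sites are $*$-neighbours if $|x-y|=1$. Without the star, paths and connectedness refer to nearest neighbours.

\begin{theoA}[Lemma 2.23 of \cite{Kes}; see also \cite{Tim}]\label{C}
Let $F\subset\Z^d$ be finite and $*$-connected. Let $\partial^*F$ be the set of sites outside $F$ that have a $*$-neighbour in $F$ and are joined to infinity by a path avoiding $F$. Then $\partial^*F$ is connected.
\end{theoA}

A \emph{bad cluster} is a $*$-connected component of bad sites. The field of bad sites is $2m$-dependent, and its density tends to $0$ with $\eps$. By a Peierls argument, we can fix $\eps$ so that the bad cluster of a given site has diameter at least $n$ with probability at most $e^{-n}$. Let $r(z)$ be the least integer $n\ge m+3$ such that, for every $n'\ge n$, all bad clusters meeting $B(z,5n')$ have diameter less than $n'$. Then $r$ is stationary and has an exponential tail.

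Let $\C$ be the union of the infinite connected components of good sites, and let $\chi=\one_\C$.

\begin{lemma}\label{l:geo}
Let $n\ge r(z)$.
\begin{enumerate}
\item[(i)] Any two sites of $\C\cap B(z,5n)$ are joined by a path in $\C\cap B(z,6n)$.
\item[(ii)] There are disjoint sets $D,S\subset B(z,3n)$ such that $B(z,n)\subset D$, the set $S$ is a connected subset of $\C$, and every site outside $D$ with a neighbour in $D$ belongs to $S$.
\item[(iii)] Changing the status, good or bad, of sites of $B(z,n)$ does not change $\C\setminus D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x,y\in B(z,5n)$ belong to connected good sets of diameter at least $n$. Join them by a path in $B(z,5n)$, and let $F$ be a bad cluster met by this path. Since $F$ has diameter less than $n$, both $x$ and $y$ are joined to infinity outside $F$. So the sites just before the first visit to $F$ and just after the last one are in $\partial^*F$. By Theorem~\ref{C}, the piece between them can be replaced by a path in $\partial^*F$, which is good and contained in $B(z,6n)$. Repeating this gives a good path from $x$ to $y$. In particular (i) holds.

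Now let $F$ be the union of $B(z,n)$ and of the bad clusters meeting $B(z,n+1)$, and set $S=S_n=\partial^*F$. This set is good, connected, contained in $B(z,2n+1)$, and separates $z$ from infinity. By the first paragraph, $S_{n'}$ and $S_{n'+1}$ are joined by a good path for all $n'\ge n$. Hence $S\subset\C$, and (ii) holds with $D$ the component of $z$ in $\Z^d\setminus S$.

Finally, $S$ stays good after the change in (iii), and a good path that crosses $D$ can be rerouted through $S$. So, before and after the change, $x\notin D$ is in $\C$ if and only if it is joined to infinity by a good path avoiding $D$.
\end{proof}

\subsection{The induced chain}
Let $T_0<T_1<\cdots$ be the successive times at which $X$ is in $\C$. Set $Y_k=X_{T_k}$, and let $q$ be the transition kernel of $Y$. By Lemma~\ref{l:geo}, $\C$ is non-empty and connected, and the walk started at $z$ visits $\C$ at a positive time before leaving $B(z,3r(z))$. Moreover $q(x,y)\ge\eps$ for neighbours $x,y\in\C$.

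The reversed chain, with transition probabilities $\pi(x)\w_{x,y}/\pi(y)$ from $y$ to $x$, returns to $\C$ for the same reason. Its induced kernel is $\pi(x)q(x,y)/\pi(y)$, whence
\begin{equation}\label{e:inv}
\sum_{x\in\C}\pi(x)q(x,y)=\pi(y),\qquad y\in\C.
\end{equation}
Define the equivalent probabilities
\[
\P^*=\P(\,\cdot\mid0\in\C),\qquad\Q=\frac{\chi(0)\pi(0)}{\E[\chi(0)\pi(0)]}\,\P .
\]
We use the same letters for the joint laws of $\w$ and of the walk started at $0$. By \eqref{e:inv} and translation invariance, the chain $(\tau_{Y_k}\w)$ is stationary under $\Q$. It is also ergodic. Indeed, the indicator of an invariant set takes a single value at all $\tau_x\w$, $x\in\C$, and this value is a translation invariant function of $\w$. Consequently, shifting the walk and the environment to time $T_1$ is an ergodic transformation preserving $\Q$.

Let $v=\E_\Q[Y_1]$. Then $Y_k/k\to v$ a.s.\ under $\P^*$. If $d_\alpha=0$, the law of $Y$ under $\P^*$ is invariant under $x\mapsto-x$, so $v=0$.

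Let $\mathcal N=\{z:|z|\le6\max(r(0),r(z))\}$. We have $\P(z\in\mathcal N)\le Ce^{-c|z|}$. Proposition~\ref{p:pi}, with the inequalities of H\"older and Minkowski, therefore gives the following.

\begin{lemma}\label{l:holder}
Let $1<t'<t$, and let $p$ be large enough in terms of $t$ and $t'$. If $F\in L^t(\P)$, then $\sum_{z\in\mathcal N}|F|\circ\tau_z\in L^{t'}(\Q)$. Every family bounded in $L^{t'}(\Q)$ is uniformly integrable under $\P^*$.
\end{lemma}

\section{The variance estimate}\label{s:var}
Let $\lambda\in(0,1]$. Let $\nu$ be an integer variable, independent of everything else, with $P(\nu\ge k)=(1+\lambda)^{-k}$ for $k\ge0$. We study the function
\begin{equation}\label{e:h}
h(x)=E_x\big[\varphi(Y_\nu)(1-\mu)^{T_\nu}\big],\qquad x\in\Z^d,
\end{equation}
in two cases.
\begin{itemize}
\item \emph{Case 1}: $\mu=0$ and $\varphi(x)=\ell\cdot x$, for a fixed $\ell\in\R^d$.
\item \emph{Case 2}: $0<\mu\le\frac12$ and $\varphi=1$.
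\end{itemize}
In both cases $h-\varphi$ is stationary.

The function $h$ is the mean payoff of the following \emph{killed walk}. At each visit to a site $x\in\C$, the walk dies with probability $\lambda/(1+\lambda)$ and receives $\varphi(x)$; we call this a $\lambda$-death. If this does not happen, or if $x\notin\C$, it dies with probability $\mu$ and receives $0$; we call this a $\mu$-death. Otherwise it jumps according to $\w$.

For $x\in\C$, set
\[
\mathcal E(x)=\sum_yq(x,y)(h(y)-h(x))^2+\lambda^2(h(x)-\varphi(x))^2 .
\]

\begin{proposition}\label{p:var}
In both cases,
\[
\E\big[(h(0)-\E h(0))^2\big]+\E_\Q\big[(h(0)-\E h(0))^2\big]\le C\lambda^{-5/6}\big(\E_\Q\mathcal E(0)+\lambda^2+\mu^{11\kappa/12}\big).
\]
\end{proposition}

Let $\eta\in(0,\frac18]$ be a small number depending only on $d$, fixed at the end of the proof. Let $\Lambda$ be the least integer $n$ such that, for all $x\in\Z^d$,
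\[
\max\big(r(x),\ \chi(x)\pi(x),\ \chi(x)/\pi(x)\big)\le\max(n,|x|^\eta).
\]
A union bound gives
\begin{equation}\label{e:Lambda}
\P(\Lambda>n)\le Cn^{d/\eta-p}.
\end{equation}
Started at $z$, the walk stays within distance $3\Lambda\sqrt{1+|z|}$ of $z$ until its next visit to $\C$. So $\sqrt{1+|X|}$ grows by at most $2\Lambda$ from one visit to the next. Hence, under $P_x$,
\begin{equation}\label{e:crude}
\max_{j\le T_k}|X_j|\le C\big(|x|+\Lambda^2(k+1)^2\big),\qquad\text{and}\qquad|h(x)|\le C(|x|+\Lambda^2\lambda^{-2}).
\end{equation}
Set $n_\lambda=\max(n_0,\lceil\lambda^{-2\eta}\rceil)$, where $n_0$ is a large constant integer.

\subsection{The Green function}
For $x\in\Z^d$ and $y\in\C$, let
\[
G_\lambda(x,y)=\sum_{k\ge0}(1+\lambda)^{-k-1}P_x(Y_k=y).
\]

\begin{lemma}\label{l:green}
If $n\ge\max(\Lambda,n_\lambda)$ and $y\in\C\cap B(0,3n)$, then
\[
\sup_xG_\lambda(x,y)\le Cn^K,\qquad\sum_{x\in\Z^d}G_\lambda(x,y)^2\le Cn^K\lambda^{-4/5}.
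\]
\end{lemma}
\begin{proof}
Write $\gamma=G_\lambda(\cdot,y)$. On $\C$ we have $(1+\lambda)\gamma-q\gamma=\one_y$, and $\gamma\le1/\lambda$. Using \eqref{e:inv}, we obtain
\begin{equation}\label{e:energy}
\sum_{x\in\C}\pi(x)\gamma(x)=\frac{\pi(y)}\lambda,\qquad
\frac12\sum_{x,x'\in\C}\pi(x)q(x,x')(\gamma(x)-\gamma(x'))^2\le\pi(y)\gamma(y).
\end{equation}
Let $\bar\gamma(x)$ be the maximum of $\gamma$ on $\C\cap B(x,3r(x))$. Then $\gamma\le\bar\gamma$ on $\Z^d$.

Set $R=n^{1/\eta}\ge\lambda^{-2}$. From a site $z$ with $|z|\ge R/8$, the next site of $\C$ visited is within distance $3(8|z|)^\eta\le|z|^{1/4}$, if $n_0$ is large. Such a step decreases $|z|^{3/4}$ by at most $1$. Starting from $|x|\ge R/4$, it thus takes at least $c|x|^{3/4}$ steps of $Y$ to reach $y$. Since $\lambda\ge(4|x|)^{-1/2}$, we get $\gamma(x)\le Ce^{-c|x|^{1/4}}$. The same bound follows for $\bar\gamma(x)$ when $|x|\ge R/2$.

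In $B(0,R)$ we have $r\le n$, and $1/n\le\pi\le n$ on $\C$. Let $x\sim x'$ with $|x|\le R/2$. By Lemma~\ref{l:geo}(i), the sites where $\bar\gamma(x)$ and $\bar\gamma(x')$ are attained are joined by a path in $\C\cap B(x,6n)$. So
\[
(\bar\gamma(x)-\bar\gamma(x'))^2\le Cn^d\sum_{z\sim z'\text{ in }\C\cap B(x,6n)}(\gamma(z)-\gamma(z'))^2 .
\]
We sum over $x$, and use \eqref{e:energy}, the bound outside $B(0,R/2)$, and $\gamma(y)\ge\frac12$. This gives
\[
\|\nabla\bar\gamma\|_2^2\le Cn^{2d+2}\gamma(y),\qquad\text{and similarly}\qquad\|\bar\gamma\|_1\le Cn^{d+2}/\lambda .
\]
Since $2d/(d-2)\le6$, the Sobolev inequality on $\Z^d$ gives $\|\bar\gamma\|_6\le C\|\nabla\bar\gamma\|_2$. As $\gamma(y)\le\|\bar\gamma\|_6$, it follows that $\|\bar\gamma\|_6\le Cn^{2d+2}$. This proves the first claim. The second follows from $\|\bar\gamma\|_2^2\le\|\bar\gamma\|_1^{4/5}\|\bar\gamma\|_6^{6/5}$.
\end{proof}

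\subsection{Proof of Proposition~\ref{p:var}}
Let $\w'$ be obtained from $\w$ by resampling $\w_0$, and mark with a prime the objects attached to $\w'$. By the Efron--Stein inequality and translation invariance,
\begin{equation}\label{e:ES}
\E\big[(h(0)-\E h(0))^2\big]\le\frac12\,\E\sum_x(h'(x)-h(x))^2 .
\end{equation}
Set $n=\max(\Lambda,\Lambda',n_\lambda)$, and take $D,S$ from Lemma~\ref{l:geo} for $\w$, with $z=0$. Outside $D$ we have $\w=\w'$ and $\chi=\chi'$.

Define $\tilde h=h$ outside $D$. For $x\in D$, let $\tilde h(x)$ be the mean payoff of the killed walk in $\w'$ started at $x$ and stopped on leaving $D$, where it receives the value of $h$ at the exit point. The same description in $\w$ gives $h(x)$. Let $\Delta=\max_D|\tilde h-h|$.

Follow $\tilde h$ along the killed walk in $\w'$, replacing it by the payoff after death. The conditional mean increment of this process vanishes outside $S$, and is at most $\Delta/(1+\lambda)$ in absolute value on $S$. Optional stopping, which is justified by \eqref{e:crude}, gives
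\[
|h'(x)-\tilde h(x)|\le\Delta\sum_{y\in S}G'_\lambda(x,y).
\]
By Lemma~\ref{l:green},
\begin{equation}\label{e:infl}
\sum_x(h'(x)-h(x))^2\le Cn^K\lambda^{-4/5}\Delta^2 .
\end{equation}

We now bound $\Delta$. Fix $y_0\in S$, and compare both $h$ and $\tilde h$ on $D$ with $h(y_0)$. There are three contributions.
\begin{itemize}
\item If the walk leaves $D$ alive, its payoff differs from $h(y_0)$ by at most the oscillation of $h$ on $S$. As $S$ is connected, the square of this oscillation is at most $Cn^d\sum_{x\in S}\mathcal E(x)$.
\item A $\lambda$-death in $D$ has probability at most $C\lambda n^K$ in either environment, by Lemma~\ref{l:green}. The payoff then differs from $h(y_0)$ by at most $Cn+|h(y_0)-\varphi(y_0)|$.
\item A $\mu$-death at $x\in D$ has probability at most $1\wedge\mu g(x)$, or $1\wedge\mu g'(x)$ in $\w'$. It occurs only in Case 2, where $0\le h\le1$.
\end{itemize}
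Since $\pi\ge1/n$ on $S$, we conclude that
\begin{equation}\label{e:Delta}
\Delta^2\le Cn^K\sum_{|x|\le3n}\Big(\chi(x)\pi(x)\mathcal E(x)+\lambda^2+(1\wedge\mu g(x))^2+(1\wedge\mu g'(x))^2\Big).
\end{equation}

On $\{n=n_\lambda\}$, we insert \eqref{e:Delta} in \eqref{e:infl}. By stationarity and Theorem~\ref{B}, each summand of \eqref{e:Delta} has mean at most $C(\E_\Q\mathcal E(0)+\lambda^2+\mu^{11\kappa/12})$. On $\{n>n_\lambda\}$, we use instead $\Delta\le Cn^2\lambda^{-2}$, which follows from \eqref{e:crude}. Thus
\[
\E\big[(h(0)-\E h(0))^2\big]\le Cn_\lambda^K\lambda^{-4/5}\big(\E_\Q\mathcal E(0)+\lambda^2+\mu^{11\kappa/12}\big)+C\lambda^{-5}\,\E[\Lambda^K;\Lambda>n_\lambda].
\]
We have $d\Q/d\P\le C\Lambda$. Splitting according to whether $\Lambda\le n_\lambda$, and using \eqref{e:crude} again, we get a bound of the same form for $\E_\Q[(h(0)-\E h(0))^2]$, with a larger $K$.

Now fix $\eta$ with $2\eta K\le\frac1{30}$, so that $n_\lambda^K\lambda^{-4/5}\le C\lambda^{-5/6}$. By \eqref{e:Lambda}, the last term is at most $C\lambda^2$ for $p$ large.\qed

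\section{Martingale approximation of the induced chain}\label{s:mart}
Let $\mathcal F_k=\sigma(\w,X_0,\dots,X_{T_k})$. In this section $\|\cdot\|$ is the norm of $L^2(\Q)$. The passage from a resolvent bound to a quenched martingale approximation is due to Maxwell and Woodroofe \cite{MW}, Derriennic and Lin \cite{DL}, and Rassoul-Agha and Sepp\"al\"ainen \cite{RS}. We include the short argument.

\begin{proposition}\label{p:mart}
Under $\Q$ there is an $\R^d$-valued $(\mathcal F_k)$-martingale $M$, with $M_0=0$ and stationary ergodic square integrable increments, such that
\[
Y_k=kv+M_k+o(\sqrt k)\qquad\text{a.s.}
\]
The covariance matrix $\Sigma_0$ of $M_1$ is positive definite.
\end{proposition}
\begin{proof}
\emph{The resolvent.} Take $h$ from Case 1, and set $u_\lambda=h-\varphi-\ell\cdot v/\lambda$. This function is stationary, and on $\C$
\[
(1+\lambda)u_\lambda-qu_\lambda=b,\qquad\text{where }b(x)=E_x[\ell\cdot(Y_1-x-v)].
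\]
Hence $\E_\Q u_\lambda(0)=0$ and $\lambda\|u_\lambda\|\le\|b\|<\infty$. Let $J^\lambda_k=u_\lambda(Y_k)-u_\lambda(Y_{k-1})$. Then $\E_\Q\mathcal E(0)\le C(1+\|J_1^\lambda\|^2)$, and Proposition~\ref{p:var} gives
\[
\lambda\|u_\lambda\|^2\le C\lambda^{1/6}(1+\|J_1^\lambda\|^2).
\]
With $w=u_\lambda-u_{\lambda/2}$, stationarity gives
\[
\|J_1^\lambda-J_1^{\lambda/2}\|^2=2\langle w,w-qw\rangle=2\langle w,\tfrac\lambda2u_{\lambda/2}-\lambda u_\lambda\rangle\le C\lambda(\|u_\lambda\|^2+\|u_{\lambda/2}\|^2).
\]
Therefore $\|J_1^\lambda-J_1^{\lambda/2}\|\le C\lambda^{1/12}(1+\|J_1^\lambda\|+\|J_1^{\lambda/2}\|)$. From now on $\lambda$ ranges over the numbers $2^{-i}$. By iteration, $\|J_1^\lambda\|$ is bounded. So $J_k^\lambda$ has a limit $J_k$ in $L^2(\Q)$, and
\begin{equation}\label{e:rate}
\|J_1^\lambda-J_1\|+\sqrt\lambda\,\|u_\lambda\|\le C\lambda^{1/12}.
\end{equation}

\emph{The remainder.} We have $\E_\Q[J_k^\lambda\mid\mathcal F_{k-1}]=(\lambda u_\lambda-b)(Y_{k-1})$, which tends to $-b(Y_{k-1})$. Let $R_k=J_1+\dots+J_k$. Then $\ell\cdot M_k:=\ell\cdot(Y_k-kv)+R_k$ is a martingale, and it is linear in $\ell$. The variables $J_j-J^\lambda_j+\lambda u_\lambda(Y_{j-1})$ are martingale differences of norm at most $\|J_1-J_1^\lambda\|$. So, for $k=2^i$ and $\lambda=1/k$, \eqref{e:rate} gives
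\[
\|R_k\|\le\sqrt k\,\|J_1-J_1^\lambda\|+3\|u_\lambda\|\le Ck^{5/12}.
\]
Set $Z_{i,j}=(j2^i)^{-1/2}|R_{j2^i}-R_{(j-1)2^i}|$. For $t>0$,
\[
\sum_{j\ge1}\Q(Z_{i,j}>t)\le t^{-2}2^{-i}\|R_{2^i}\|^2\le Ct^{-2}2^{-i/6}.
\]
By the Borel--Cantelli lemma, a.s.\ $Z_{i,j}\to0$ as $j\to\infty$ for each $i$, and $\sum_i\sup_jZ_{i,j}<\infty$. The binary expansion of $k$ gives $|R_k|/\sqrt k\le\sum_{i:2^i\le k}Z_{i,\lfloor k/2^i\rfloor}$. This tends to $0$ by dominated convergence.

\emph{Non-degeneracy.} Suppose that $\ell\cdot M_1=0$ a.s. Then $\|h(Y_1)-h(0)-\ell\cdot v\|\to0$ as $\lambda\to0$. Hence, uniformly over $x\sim y$,
\begin{equation}\label{e:deg}
\E\big[\pi(x)\chi(x)\chi(y)(h(y)-h(x)-\ell\cdot v)^2\big]\longrightarrow0 .
\end{equation}
Exchanging $x$ and $y$ shows that $\ell\cdot v=0$. Let $\hat x$ be the site of $\C$ closest to $x$, ties being broken lexicographically. The function $h(\hat x)-\ell\cdot x$ is stationary and integrable, so $\E[h(\hat\e_i)-h(\hat0)]=\ell\cdot\e_i$. By Lemma~\ref{l:geo}(i), $\hat 0$ and $\hat\e_i$ are joined by a path in $\C\cap B(0,6r(0))$. So \eqref{e:deg} and the Cauchy--Schwarz inequality give
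\[
|\ell\cdot\e_i|\le o(1)\sum_x\E\big[\chi(x)\pi(x)^{-1};\,|x|\le6r(0)\big]^{1/2}.
\]
The sum is finite, and therefore $\ell=0$.
\end{proof}

\section{The Laplace transform of the clock}\label{s:clock}
In this section $h(x)=E_x[(1-\mu)^{T_\nu}]$ is the function of Case 2. Thus $1-h(x)$ is the probability of a $\mu$-death. Set
\[
\phi(\mu)=\mu^\kappa\quad\text{if }\kappa<1,\qquad\phi(\mu)=\mu\log(1/\mu)\quad\text{if }\kappa=1 .
\]

\begin{proposition}\label{p:clock}
There is a constant $c_*\in(0,\infty)$ such that, along any sequence $\lambda,\mu\to0$ with $\phi(\mu)/\lambda\to\vartheta\in(0,\infty)$,
\[
\E h(0)\longrightarrow\frac1{1+c_*\vartheta},\qquad\E_\Q\big[(h(0)-\E h(0))^2\big]=O(\lambda^{1/12}).
\]
\end{proposition}

\subsection{Reduction to one pair}
For a pair $I$, let $\C_I\subset\C$ be defined as $\C$, but with all sites within distance $m$ of $I$ declared bad. This set depends only on the environment outside $I$. If $I$ is a trap, these sites are indeed bad, so $\C=\C_I$.

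For $z\in I$, let $\Phi_I(z)$ be the probability that the killed walk started at $z$ has a $\mu$-death in $I$. Let $\bar\Phi_I(z)$ be the conditional expectation of $\Phi_I(z)\one_{\{I\text{ is a trap}\}}$ given the environment outside $I$.

\begin{lemma}\label{l:pair}
We have $\bar\Phi_I(z)\le C\phi(\mu)\Gamma_I$. Moreover, a.s., as $\lambda,\mu\to0$,
\[
\bar\Phi_I(z)/\phi(\mu)\longrightarrow c_I\Gamma_I ,
\]
where the constant $c_I\ge0$ depends only on the direction of $I$, and is positive if $\kappa_I=\kappa$.
\end{lemma}
\begin{proof}
For $f\in\partial I$, let $\tilde a_f$ be the probability that the killed walk started at $\overline f$, with $\C_I$ in place of $\C$, never reaches $I$. It depends only on the environment outside $I$. We have $a_f\le\tilde a_f\le1$, and $\tilde a_f\to a_f$ as $\lambda,\mu\to0$.

Suppose that $I=\{x,y\}$ is a trap, so that no $\lambda$-death occurs in $I$. Let $g_x,g_y$ be the mean numbers of visits to $x,y$ of the killed walk started at $z$. Decomposing according to the last visit to $I$,
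\[
\Phi_I(z)=\mu(g_x+g_y),\qquad1-\Phi_I(z)=(1-\mu)\sum_{f\in\partial I}g_{\underline f}\,\w_f\,\tilde a_f .
\]
In the coordinates of \eqref{e:polar}, $g_y\ge(1-\mu)(1-t)g_x$, and the same holds with $x$ and $y$ exchanged. Hence
\[
\Phi_I(z)=\Big(1+\varrho\,\frac{t\,\xi\cdot\tilde a}{2\mu}\Big)^{-1},\qquad\text{with }\varrho\ge\tfrac15\text{ and }\varrho=1+O(t+\mu).
\]

For $A\in(0,1]$, consider the measure
\[
\frac{1}{\phi(\mu)}\,\frac{t^{\kappa-1}}{1+tA/(2\mu)}\,\one_{0<t<\eps}\,dt .
\]
Its mass is at most $CA^{-\kappa}$. As $\mu\to0$ and $A\to A_0>0$, it converges weakly to the point mass at $0$ of size $k_\kappa A_0^{-\kappa}$. Here $k_\kappa=2^\kappa\int_0^\infty s^{\kappa-1}(1+s)^{-1}ds$ if $\kappa<1$, and $k_1=2$. Both facts follow from the substitution $s=tA/(2\mu)$.

By \eqref{e:polar}, $\bar\Phi_I(z)/\phi(\mu)$ is the integral of a bounded function against this measure, taken with $A=\xi\cdot\tilde a$, and then against $\mathcal D_I(d\xi)$. As $(t,\mu)\to0$, that function tends uniformly to a positive constant if $\kappa_I=\kappa$, and to $0$ otherwise. Since $\xi\cdot\tilde a\ge\xi\cdot a$ and $\Gamma_I<\infty$ a.s., dominated convergence in $\xi$ concludes the proof.
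\end{proof}

\subsection{Proof of Proposition~\ref{p:clock}}
On $\C$ we have $(1+\lambda)h\le\lambda+qh$. As $0\le h\le1$, this gives $\E_\Q[h(0)(h-qh)(0)]\le\lambda$, and so $\E_\Q\mathcal E(0)\le3\lambda$. Moreover $\mu^\kappa=O(\lambda)$. Hence the right-hand side in Proposition~\ref{p:var} is $O(\lambda^{1/12})$. This proves the second claim, and shows that $\E^*h(0)-\E h(0)\to0$. It remains to prove that
\begin{equation}\label{e:fixed}
1-\E^*h(0)=c_*\vartheta\,\E^*h(0)+o(1).
\end{equation}

Let $s=\min(1,(\kappa+\kappa')/2)$, so that $\mu^s=o(\phi(\mu))$. By Lemma~\ref{l:mom}, the variables $\Gamma_I$ and $g(0)^s\one_{\{0\text{ is in no trap}\}}$ belong to $L^t(\P)$, for some $t>1$ depending only on the weights. We fix $t'\in(1,t)$ and use Lemma~\ref{l:holder} with these exponents. For a function $F$ of the environment, set
\[
\mathcal A_\lambda F=\lambda\sum_{k\ge0}(1+\lambda)^{-k}E_0[F(\tau_{Y_k}\w)] .
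\]
By stationarity, $\|\mathcal A_\lambda F\|_{L^{t'}(\Q)}\le2\|F\|_{L^{t'}(\Q)}$.

\emph{Step 1: deaths outside the traps.} Between $T_k$ and $T_{k+1}$, the walk stays in $B(Y_k,3r(Y_k))$. From any starting point, the probability of a $\mu$-death at $z$ is at most $1\wedge\mu g(z)\le\mu^sg(z)^s$. So, on $\{0\in\C\}$, the probability of a $\mu$-death outside the traps is at most
\[
\frac{\mu^s}{\lambda}\,\mathcal A_\lambda F,\qquad F=\sum_{z\in\mathcal N}g(z)^s\one_{\{z\text{ is in no trap}\}} .
\]
Its mean under $\P^*$ tends to $0$.

\emph{Step 2: averaging over the environment of each pair.} Let $\sigma_I$ be the hitting time of $I$. For $z\in I$, let $\p_I(z)$ be the probability that the killed walk started at $0$ reaches $I$, and does so at $z$. Let $\p^\circ_I(z)\ge\p_I(z)$ be the same probability with $\C_I$ in place of $\C$. It depends only on the environment outside $I$. Traps are disjoint, and $\C=\C_I$ when $I$ is a trap. The Markov property therefore gives
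\begin{equation}\label{e:avg}
\E\big[\chi(0)P_0(\mu\text{-death in a trap})\big]=\sum_I\sum_{z\in I}\E\big[\one_{\{0\in\C_I\}}\,\p_I^\circ(z)\,\bar\Phi_I(z)\big].
\end{equation}

Let $z_I$ be the first site of $I$ in lexicographic order, and let $B_I=B(z_I,3r(z_I))$. By Lemma~\ref{l:geo}, $\C\setminus\C_I\subset B_I$, and a walk started in $\C$ visits $\C\cap B_I$ no later than $I$. Before its first visit to $\C\cap B_I$, the two killing rules agree. Hence, on $\{0\in\C\}$, with $\bar\p_I=\sum_k(1+\lambda)^{-k}P_0(Y_k\in B_I)$,
\[
\sum_{z\in I}\p_I^\circ(z)\le\bar\p_I,\qquad\sum_{z\in I}\big(\p^\circ_I(z)-\p_I(z)\big)\le\bar\p_I\Big(1\wedge\lambda\sum_{y\in B_I}g(y)\Big).
\]

We now make three replacements in \eqref{e:avg}. First we replace $\one_{\{0\in\C_I\}}$ by $\chi(0)$. This only affects pairs with $0\in B_I$, for which $z_I\in\mathcal N$, so it costs $O(\phi(\mu))$. Then we replace $\bar\Phi_I(z)$ by $\phi(\mu)c_I\Gamma_I$, and $\p_I^\circ$ by $\p_I$. By Lemma~\ref{l:pair} and the last display, the error inside the expectation is at most
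\[
\phi(\mu)\sum_I\bar\p_I\Gamma_I\delta_I=\frac{\phi(\mu)}\lambda\,\mathcal A_\lambda\Big(\sum_{I:\,0\in B_I}\Gamma_I\delta_I\Big),
\]
where the $\delta_I$ are stationary, uniformly bounded, and tend to $0$ a.s. By dominated convergence, this error tends to $0$ in $L^{t'}(\Q)$, hence in $L^1(\P^*)$. Together with Step 1, we obtain
\begin{equation}\label{e:Xi}
1-\E^*h(0)=\phi(\mu)\,\E^*[\Xi]+o(1),\qquad\Xi=\sum_{I:\,\sigma_I<\infty}c_I\Gamma_I(1+\lambda)^{-N_I}(1-\mu)^{\sigma_I},
\end{equation}
where $N_I$ is the number of visits to $\C$ strictly before $\sigma_I$.

\emph{Step 3: the ergodic theorem.} Let $A_k=\sum_{I:\,\sigma_I<T_k}c_I\Gamma_I$. This weighted range is subadditive, and $A_1\in L^{t'}(\Q)$. By Kingman's theorem, $A_k/k$ converges a.s.\ to a constant $c_*<\infty$. Since $\Gamma_I\ge1$ and $c_I>0$ in at least one direction, $A_k$ is at least a positive constant times the number of $j<k$ such that the walk does not return to $Y_j$ after $T_j$. This number is equivalent to $k\,\E_\Q[1/g(0)]$, so $c_*>0$.

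Set $w_k=(1+\lambda)^{-k}(1-\mu)^{T_k}$. This sequence is non-increasing, and
\[
\sum_{k\ge0}w_{k+1}(A_{k+1}-A_k)\le\Xi\le\sum_{k\ge0}w_k(A_{k+1}-A_k).
\]
Let $\delta>0$. A.s.\ there is $C_\delta<\infty$ such that $|A_k-c_*k|\le C_\delta+\delta k$ for all $k$. By summation by parts, both sums differ from $c_*\sum_kw_k$ by at most $c_*+C_\delta+\delta\sum_kw_k$. As $\lambda\sum_kw_k\le2$, it follows that
\[
\lambda\Xi-c_*\lambda\sum_{k\ge0}w_k\longrightarrow0\qquad\text{a.s.}
\]
By subadditivity and stationarity, $\|A_{k+1}-A_k\|_{L^{t'}(\Q)}\le\|A_1\|_{L^{t'}(\Q)}$. So $\lambda\Xi$ is bounded in $L^{t'}(\Q)$, and the convergence also holds in $L^1(\P^*)$. Finally $\lambda E_0[\sum_kw_k]=(1+\lambda)h(0)$. With \eqref{e:Xi}, this proves \eqref{e:fixed}.\qed

\section{Passing to the limit: proof of Theorems~\ref{t:sym} and~\ref{t:gen}}\label{s:limit}
Let $\mathsf t_n=n^{1/\kappa}$ if $\kappa<1$, and $\mathsf t_n=n\log n$ if $\kappa=1$. Set
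\[
\mathsf B^{(n)}_t=M_{\lfloor nt\rfloor}/\sqrt n,\qquad V^{(n)}_t=T_{\lfloor nt\rfloor}/\mathsf t_n .
\]
Until the last step, $n$ ranges over the integers $j^{13}$.

\emph{The clock.} For $\zeta>0$ and $x\in\C$, let $F_n(x,t)=E_x[\exp(-\zeta V_t^{(n)})]$. For $\theta>0$, take $1+\lambda=e^{\theta/n}$ and $1-\mu=e^{-\zeta/\mathsf t_n}$ in Case 2. Then $\phi(\mu)/\lambda\to\zeta^\kappa/\theta$, and
\[
h(x)=\int_0^\infty\theta e^{-\theta t}F_n(x,t)\,dt .
\]
By stationarity and Proposition~\ref{p:clock}, $\E_\Q[(h(Y_{\lfloor ns\rfloor})-\E h(0))^2]=O(n^{-1/12})$. This is summable along our sequence. Hence, for $\Q$-almost every $\w$, and all rational $s\ge0$ and $\theta,\zeta>0$,
\[
\int_0^\infty\theta e^{-\theta t}F_n(Y_{\lfloor ns\rfloor},t)\,dt\longrightarrow\frac\theta{\theta+c_*\zeta^\kappa}=\int_0^\infty\theta e^{-\theta t}e^{-c_*t\zeta^\kappa}dt
\]
in $P_0$-probability. The functions $F_n(x,\cdot)$ are non-increasing, with values in $[0,1]$. By Helly's theorem and uniqueness of Laplace transforms, $F_n(Y_{\lfloor ns\rfloor},t)\to e^{-c_*t\zeta^\kappa}$ locally uniformly in $t$, in probability. By the Markov property,
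\begin{equation}\label{e:incr}
E_0\Big[e^{-\zeta(V^{(n)}_{s+t}-V^{(n)}_s)}\,\Big|\,\mathcal F_{\lfloor ns\rfloor}\Big]\longrightarrow e^{-c_*t\zeta^\kappa}\qquad\text{in $P_0$-probability}.
\end{equation}

\emph{Joint convergence.} The ergodic theorem gives the convergence of the conditional covariances of $M$, and the Lindeberg condition. So, for $\Q$-almost every $\w$, the martingale invariance principle shows that $\mathsf B^{(n)}$ converges under $P_0$ to a Brownian motion with covariance $\Sigma_0$. Moreover $\sup_kE_0|M_k|^2/k<\infty$ for $\Q$-almost every $\w$, by the pointwise ergodic theorem for Markov operators.

Fix an environment with all these properties. Let $(\tilde{\mathsf B},\tilde V)$ be a limit point of $(\mathsf B^{(n)},V^{(n)})$, the second component being observed at rational times. By \eqref{e:incr}, $\tilde V$ extends to a subordinator with the law of $(V_{c_*t})$, and $e^{-\zeta\tilde V_t+c_*t\zeta^\kappa}$ is a martingale in the joint filtration of $(\tilde{\mathsf B},\tilde V)$. By uniform integrability, $\tilde{\mathsf B}$ is a martingale in this filtration, and hence so is $e^{i\ell\cdot\tilde{\mathsf B}_t+t\,\ell\cdot\Sigma_0\ell/2}$.

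The first exponential martingale has finite variation, the second is continuous, and both are bounded on compact intervals. Their product is therefore a martingale. So $(\tilde{\mathsf B},\tilde V)$ has independent increments, and their Fourier--Laplace transform factorizes. Thus $\tilde{\mathsf B}$ and $\tilde V$ are independent, which identifies the limit.

\emph{The time change.} Let $k_n(t)=\max\{k:T_k\le\mathsf t_nt\}$. Since $\tilde V$ is strictly increasing and unbounded, $k_n/n$ converges locally uniformly in law to its inverse $\tilde L$, jointly with $\mathsf B^{(n)}$. For $T_k\le j<T_{k+1}$ we have $|X_j-Y_k|\le3r(Y_k)$. This is $o(\sqrt k)$ a.s., because $r(Y_k)$ is stationary and square integrable under $\Q$. By Proposition~\ref{p:mart},
\[
X_{\lfloor\mathsf t_nt\rfloor}=k_n(t)\,v+M_{k_n(t)}+o(\sqrt n)
\]
in probability, uniformly for $t$ in compact sets. With $\Pi$ the projection on $v^\perp$, we get
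\[
\big(n^{-1}X_{\lfloor\mathsf t_nt\rfloor},\ n^{-1/2}\Pi X_{\lfloor\mathsf t_nt\rfloor}\big)_{t\ge0}\Longrightarrow\big(\tilde L_tv,\ \Pi\tilde{\mathsf B}(\tilde L_t)\big)_{t\ge0}.
\]
As $\tilde L$ has the law of $L/c_*$, this is the limit in Theorem~\ref{t:gen}, with $\bar v=v/c_*$ and $\Sigma=\Sigma_0/c_*$.

For a large integer $N$, let $n$ be the largest term of our sequence with $\mathsf t_n\le N$. Then $N/\mathsf t_n\to1$ and $b_N^2/n\to1$. Since the limit process is continuous, the convergence holds along all integers.

We have proved the convergence for $\Q$-almost every $\w$, that is, for $\P^*$-almost every $\w$. By translation invariance, it holds for $\P$-almost every $\w$ from every starting point in $\C$. The walk started at $0$ reaches $\C$ in finite time, so the Markov property gives Theorem~\ref{t:gen}. If $d_\alpha=0$, then $v=0$ and $\Pi$ is the identity, which gives Theorem~\ref{t:sym}.\qed

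\end{document}
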